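\documentclass[12pt]{article}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Smooth Singularities Always Scatter: Analyticity of Non-scattering Boundaries without a Non-degeneracy Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Cakoni and Vogelius proved that an inhomogeneity with analytic refractive index $n$ scatters an incident wave $v$ if its boundary has a non-analytic point at which $(n-1)v\neq0$. We show that this non-degeneracy condition can be dropped altogether when the boundary is $C^\infty$ near the point. The result holds in every dimension, and both the wave and the contrast may vanish in an arbitrary way, as long as they do not vanish identically. It follows from a free boundary theorem: a $C^\infty$ hypersurface on which a solution of $\Delta u+qu=f$ has zero Cauchy data is real analytic, whenever $q$ and $f\not\equiv0$ are real analytic. In this theorem $C^\infty$ cannot be replaced by any finite order of smoothness.
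\end{abstract}

\noindent{\bf Key words:} inverse scattering, inhomogeneous media, non-scattering, degenerate free boundary problems, analyticity.\\
\noindent{\bf AMS subject classifications:} 35R35, 35P25, 35A20, 35J25

\section{Introduction}

Which geometric features of a penetrable body guarantee that it is seen by every incoming wave, at every frequency? Corners and edges are known to have this property. In this paper we show that the mildest possible singularity has it as well, namely a point near which the boundary is infinitely differentiable but not analytic.

Let $D\subset\R^m$, $m\ge2$, be a bounded Lipschitz domain with connected exterior and outer normal $\nu$. Let $n\in L^\infty(D)$ be its real refractive index, and let $k>0$. An incident wave is a solution $v$ of $\Delta v+k^2v=0$ in a neighborhood of $\overline D$. The scattered field is the outgoing solution of $\Delta u+k^2u=k^2(1-n)(u+v)\chi_D$. By Rellich's lemma and unique continuation, its far field vanishes exactly when $u=0$ outside $D$. Thus $v$ is not scattered if and only if there is $u\in H^2(D)$ with
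\begin{equation}\label{nsp}
\Delta u+k^2nu=k^2(1-n)v\quad\mbox{in } D,\qquad u=\frac{\partial u}{\partial\nu}=0\quad\mbox{on }\partial D .
\end{equation}

Two groups of results give obstructions to (\ref{nsp}). The first places no restriction on the wave, but requires a singularity of finite order and of a specific shape. It begins with the right corners of Bl{\aa}sten, P\"aiv\"arinta and Sylvester \cite{BPS}. It includes the corners, edges and circular cones of Elschner and Hu \cite{EH}, and the piecewise analytic planar interfaces of Li, Hu and Yang \cite{LHY}, where some derivative of the boundary jumps. More recently Salo and Shahgholian \cite{SS2} treated non-$C^1$ points of convex or piecewise $C^1$ planar domains, and edge points in higher dimensions.

The second group allows general singularities, but restricts the wave. Cakoni and Vogelius \cite{CV} viewed $\partial D$ as a free boundary. Building on \cite{Ca,KN,Wi}, they proved for $m=2,3$ that if $n$ is analytic and (\ref{nsp}) holds, then $\partial D$ is analytic near every point $x_0$ with
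\begin{equation}\label{nondeg}
(n(x_0)-1)\,v(x_0)\ne0 .
\end{equation}
Salo and Shahgholian \cite{SS1} extended this to all dimensions and to rougher domains. They also considered waves that vanish to exactly first order along a whole piece of $\partial D$. Real waves have many zeros, so (\ref{nondeg}) is a real restriction. The problem of removing it is raised in \cite{SS1,SS2}, and the recent survey \cite{KSS} lists regularity for vanishing or sign changing sources among the main open questions; see also \cite{CV2}.

We remove (\ref{nondeg}) for $C^\infty$ boundaries, in all dimensions and with no hypothesis on the zero set of $(n-1)v$. For instance, a homogeneous cube with $n\neq1$, whose edges and vertices have been rounded off in a $C^\infty$ fashion, scatters every incident wave at every wave number.

The hodograph transform of \cite{KN} is not available where the source $f$ vanishes, and we proceed differently. If $\partial D$ is a graph of small height $\delta$ over an analytic hypersurface, then to first order $f\delta$ is an analytic function. Dividing by $f$ gives a better analytic approximation of $\partial D$. We repeat this step in a Newton scheme on shrinking complex domains, in the manner of \cite{Mo}. The main difficulty is to show that the domains do not shrink to a point, since the complex zeros of $f$ on the unknown surface move from step to step and can be very singular. We control them by an inequality of Bochnak--{\L}ojasiewicz type \cite{BL}, which we prove by adapting the monomialization algorithms of \cite{BM,DS,RSW}. The linear step uses a complex deformation of the radial variable, as in complex scaling \cite{AC}, and a Carleman estimate of classical type \cite{Ho}. The theorem is analogous to the reflection principle for smooth CR mappings \cite{BJT}, though we do not use that theory.

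\section{Statement of our main results}

We say that $n$ is real analytic near $x_0\in\partial D$ if it agrees, in $D$ near $x_0$, with a function that is real analytic in a full neighborhood of $x_0$. The proofs are given in Section \ref{proof}.

\begin{theorem}\label{main}
Let $m\ge2$, $k>0$ and $x_0\in\partial D$. Assume that $n$ is real analytic near $x_0$ and not identically equal to $1$ there. Assume that $\partial D$ is of class $C^\infty$ near $x_0$, but not real analytic in any neighborhood of $x_0$. Then every incident wave $v\not\equiv0$ is scattered by $(D,n)$; that is, (\ref{nsp}) has no solution.
\end{theorem}

\noindent
Some condition on $n-1$ is needed, because $\partial D$ can be modified freely in a region where $n\equiv1$. Together with \cite[Theorem 2.1]{CV} (or \cite{SS1} when $m>3$), Theorem \ref{main} gives the following strengthening of that theorem.

\begin{corollary}
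Let $\partial D$ be Lipschitz, and let $n$ be real analytic and not identically $1$ near $x_0\in\partial D$. Suppose that $v\not\equiv0$ is not scattered. Then $\partial D$ is real analytic near $x_0$, unless both $(n(x_0)-1)v(x_0)=0$ and $\partial D$ fails to be $C^\infty$ in every neighborhood of $x_0$.
\end{corollary}

\section{A free boundary regularity result}

Theorem \ref{main} is a consequence of the following local statement. For $f(0)\neq0$ it is contained in \cite{KN}.

\begin{theorem}\label{fb}
Let $m\ge2$, and suppose that near $0$ the open set $D\subset\R^m$ is one side of a $C^\infty$ hypersurface $\Gamma\ni0$. Let $q$ and $f\not\equiv0$ be real valued and real analytic in a ball $B$ centered at $0$. If $u\in H^2(D\cap B)$ is a real solution of
\begin{equation}\label{fbp}
\Delta u+qu=f\quad\mbox{in } D\cap B,\qquad u=\frac{\partial u}{\partial\nu}=0\quad\mbox{on }\Gamma\cap B,
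\end{equation}
then $\Gamma$ is real analytic near $0$.
\end{theorem}

\begin{remark}\label{sharp}
{\em No finite order of smoothness suffices, even for $q=0$ and $f=x_2$. Let $l\ge1$, and let $D\subset\C=\R^2$ be the image of a small upper half disc under
$\psi(\zeta)=\zeta+\zeta^{2l+1}(i-\frac2\pi\log\zeta)$. For real $s$ we have $\Im\psi(s)=|s|^{2l+1}$. So $\Gamma$ is $C^{2l}$ but not $C^{2l+1}$ at $0$, and $(\psi^{-1})^{4l+2}=x_2^2$ on $\Gamma$. Hence
$$u=\frac{x_2^3}{6}-\frac12\Im\int_0^{x_1+ix_2}\psi^{-1}(z)^{4l+2}\,dz$$
solves (\ref{fbp}). Adding dummy variables gives examples for all $m$. These examples concern the local problem (\ref{fbp}) only.}
\end{remark}

\noindent
By adding a dummy variable we may assume $m\ge3$ from now on. We write $Y=(y,y_m)\in\R^{m-1}\times\R$ and $B_R^+=\{|Y|<R,\ y_m>0\}$. We denote by $S$ the unit sphere of $\R^{m-1}$, and by $S_+$ the upper unit hemisphere of $\R^m$.

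\section{Analytic continuation along complex rays}

Fix $\kappa=10^{-3}$. For $\lambda=e^{s+i\vartheta}$ put
$$T(\lambda)=-s-\kappa\dist(\vartheta,\pi\mathbb Z)^2,\qquad T(0)=+\infty,\qquad E_t=\{T>t\}=e^{-t}E_0 .$$
The domain $E_t$ is a slightly flattened disc of radius $e^{-t}$. It is star shaped and symmetric in both axes. Let $\phi_t$ be the conformal map of $E_t$ onto the unit disc with $\phi_t(0)=0$ and $\phi_t'(0)>0$. It is odd, and real on the real axis. Let $G_t=-\log|\phi_t|$.

\begin{lemma}\label{green}
In $E_t$ we have $G_t\ge0.99\,(T-t)$ and $|\nabla_{s,\vartheta}\log G_t|\le C/(T-t)$. For $\sigma>0$ we have $G_{t+\sigma}(\lambda)=G_t(e^\sigma\lambda)\le G_t(\lambda)$. Finally, there is $\Lambda>1$ such that $G_{t+\sigma}\ge0.99\,G_t$ wherever $T\ge t+\Lambda\sigma$.
\end{lemma}
\begin{proof}
Take $t=0$. The function $G_0+s$ is harmonic in $E_0$ and at least $-3\kappa$ on the boundary. Thus $G_0\ge T-3\kappa$, which gives the lower bound where $T\ge1$. The function $e^{2\kappa T}-1$ is subharmonic in $(s,\vartheta)$, being the maximum of the subharmonic functions obtained by replacing $\dist(\vartheta,\pi\mathbb Z)$ with $\vartheta-l\pi$, $l\in\mathbb Z$. Comparison on $\{0<T<1\}$ gives $G_0\ge(1-3\kappa)e^{-2\kappa}T$ there. The gradient bound is Harnack's inequality, since $T$ is Lipschitz in $(s,\vartheta)$. The remaining assertions follow from scaling, domain monotonicity and the gradient bound.
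\end{proof}

Let $\cA_t$ be the algebra of real valued analytic germs $p$ at $0\in\R^{m-1}$ such that each function $\lambda\mapsto p(\lambda\omega)$, $\omega\in S$, extends holomorphically to $E_t$, and
$$\|p\|_t=\sup\{|p(\lambda\omega)|:\lambda\in E_t,\ \omega\in S\}<\infty .$$
We use the same notation for vector valued germs. Any formal power series $h(y)$ has a formal expansion
\begin{equation}\label{exp}
h(\lambda\omega)=\sum_{l\ge0}c_l(\omega)\,\phi_t(\lambda)^l .
\end{equation}
Since $\phi_t$ is odd, $c_l$ is the restriction to $S$ of a homogeneous polynomial of degree $l$, and each term of (\ref{exp}) is an analytic function of $y=\lambda\omega$. For a small constant $c_0>0$ let
$$\Omega_t=\{(\lambda,\omega)\in E_t\times\C^{m-1}:\ \dist(\omega,S)<c_0\min(1,T(\lambda)-t)\}.$$

\begin{lemma}\label{alg}
Let $p\in\cA_t$.
\begin{enumerate}
\item[(a)] If $p=O(|y|^N)$, then $\|p\|_{t+\sigma}\le e^{-0.99N\sigma}\|p\|_t$ for $\sigma>0$. In particular $|p(y)|\le(|y|e^t)^{0.99N}\|p\|_t$ for real $|y|<e^{-t}$.
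\item[(b)] The function $p(\lambda\omega)$ is holomorphic on $\Omega_t$. For $0<\sigma\le1$ we have $|(\partial^\alpha p)(\lambda\omega)|\le C_\alpha e^{|\alpha|t}\sigma^{-|\alpha|-1}\|p\|_t$ on $\Omega_{t+\sigma}$.
\item[(c)] If the coefficients in (\ref{exp}) satisfy $|c_l|\le A$ on $S$ for $l<M$, then some $p'\in\cA_t$ satisfies $p'=h+O(|y|^M)$ and $\|p'\|_t\le MA$. This applies if, for each $\omega\in S$, the series $h(\lambda\omega)$ agrees up to $O(\lambda^M)$ with a holomorphic function on $E_t$ bounded by $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from the Schwarz lemma and Lemma \ref{green}. For (c) we truncate (\ref{exp}). For (b), note that the coefficients of $p$ satisfy $|c_l|\le\|p\|_t$ on $S$. Kellogg's inequality \cite{Ke} states that $\sup_S|\nabla c|\le l\sup_S|c|$ for real homogeneous polynomials $c$ of degree $l$. Iterating it gives $|c_l(\omega)|\le e^{2l\dist(\omega,S)}\|p\|_t$ for complex $\omega$. Put $\rho=(\omega\cdot\omega)^{1/2}$. If $c_0$ is small, the $l$-th term of
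$$p(\lambda\omega)=\sum c_l(\omega/\rho)\,\phi_t(\rho\lambda)^l$$
is then bounded by $e^{-l(T(\lambda)-t)/2}\|p\|_t$ on $\Omega_t$, even with $2c_0$ in place of $c_0$. Cauchy's estimates in $\omega$ bound $\lambda^{|\alpha|}(\partial^\alpha p)(\lambda\omega)$, and the maximum principle in $\lambda$ removes the factor $\lambda^{|\alpha|}$.
\end{proof}

The next result continues the Neumann data of a linear Dirichlet problem with almost no loss of radius. Hypothesis (\ref{orth}) says that, near the flat side of $B_R^+$, rays are almost orthogonal to spheres.

\begin{proposition}\label{cont}
Let $R=e^{-t}$, $0<\sigma\le1$ and $P=\dv(a\nabla)+b$, where $a$ is symmetric and $a(0)=I$. Let $a,b,\mathsf f$ be real and analytic on $\overline{B_R^+}$. Suppose that $a(\lambda\theta)$, $b(\lambda\theta)$ and $\mathsf f(\lambda\theta)$ extend to $E_{t-\sigma}\times\overline{S_+}$, holomorphically in $\lambda$ and with $C^2$ norms at most $C_0$. Suppose also that
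\begin{equation}\label{orth}
|a(r\theta)\theta-(a(r\theta)\theta\cdot\theta)\,\theta|\le C_0R\,(\theta_m+\sigma),\qquad 0\le r\le R,\quad\theta\in S_+ .
\end{equation}
Let $U\in C^1(\overline{B_R^+})$ be a real solution of $PU=\mathsf f$ with $U=0$ on $y_m=0$. If $R$ is small, depending only on $C_0$ and $m$, then $g=\partial_mU(\cdot,0)$ belongs to $\cA_{t+\sigma}$, and
$$\|g\|_{t+\sigma}\le C(R\sigma)^{-C}(1+\|U\|_{C^1}).$$
\end{proposition}
\begin{proof}
On the half cylinder $(-\infty,0)\times S_+$ put $V(s,\theta)=U(Re^s\theta)$, so that $V\in H^1$. Let $A(s,\theta)=a(Re^s\theta)$, viewed as a bilinear form on $\R e_s\oplus T_\theta S_+$. Let $\tilde b$ and $\tilde f$ be $R^2e^{2s}$ times the values of $b$ and $\mathsf f$ at $Re^s\theta$. Fix $s_0<0$ and $\vartheta_0\in[0,\pi/2]$ with $\vartheta_0+2\sigma\le\sqrt{-s_0/\kappa}$, and define
$$\beta(s,\theta)=\min\Big\{\vartheta_0,\ \big(\sqrt{-s/\kappa}-\theta_m/2-\sigma\big)_+\Big\}.$$
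This Lipschitz function vanishes near $s=0$ and satisfies
\begin{equation}\label{beta}
|\nabla_\theta\beta|\le\tfrac12,\qquad 1+|\beta_s|\le C/(\beta+\theta_m+\sigma).
\end{equation}
For $\zeta\in\C$ put $J=1+\zeta\beta_s$ and $\rD_\zeta=(J^{-1}\partial_s,\ \nabla_\theta-\zeta J^{-1}\nabla_\theta\beta\,\partial_s)$. Consider the problem of finding $V_\zeta\in V+H^1_0$ such that
\begin{equation}\label{def}
B_\zeta(V_\zeta,\varphi):=\int J\Big[A\rD_\zeta V_\zeta\cdot\big(\rD_\zeta\varphi-(m-2)\varphi\,e_s\big)-\tilde bV_\zeta\varphi\Big]=-\int J\tilde f\varphi
\end{equation}
for all $\varphi\in H^1_0$. Here $A,\tilde b,\tilde f$ are evaluated at $(s+\zeta\beta,\theta)$. Since $\kappa\beta^2\le-s$, the problem is defined and depends holomorphically on $\zeta$ near the segment $i[-1,1]$. For $\zeta=0$ it is the equation $PU=\mathsf f$, tested against $(Re^s)^{2-m}\varphi$. By a change of variables, $V(s+\zeta\beta,\theta)$ solves it for small real $\zeta$.

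We claim that $B_\zeta$ is coercive for $\zeta=i\mu$, $|\mu|\le1$. Let $A^0=\operatorname{diag}(A_{00},A')$ be the block diagonal part of the real form $A(s,\theta)$; it equals $I+O(R)$. By (\ref{orth}) and (\ref{beta}),
$$|J|\,|A(s+\zeta\beta,\theta)-A^0|\le CR\,|J|\,(\beta+\theta_m+\sigma)\le CR .$$
In $JA^0\rD_\zeta\varphi\cdot\rD_\zeta\bar\varphi$ the mixed terms are purely imaginary, and $\Re J=1$. Therefore
$$\Re\big(JA^0\rD_\zeta\varphi\cdot\rD_\zeta\bar\varphi\big)=\big(A_{00}-\mu^2A'\nabla_\theta\beta\cdot\nabla_\theta\beta\big)\,|\varphi_s/J|^2+A'\nabla_\theta\varphi\cdot\nabla_\theta\bar\varphi .$$
The first order term, with $A$ replaced by $I$, is $-(m-2)\varphi_s\bar\varphi$, and its real part integrates to zero. Since $|J|\le C/\theta_m$, the remaining terms are bounded by $CR(|\rD_\zeta\varphi|+|\varphi|/\theta_m)|\varphi|/\theta_m$. They are absorbed by Hardy's inequality on $S_+$. For small $R$ we obtain
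$$\Re B_\zeta(\varphi,\bar\varphi)\ge\tfrac14\int\big(|\varphi_s/J|^2+|\nabla_\theta\varphi|^2\big)\ge c\sigma^2\|\varphi\|_{H^1}^2 .$$
So (\ref{def}) has a unique solution, holomorphic in $\zeta$ near $i[-1,1]$. On this segment its $H^1$ norm is at most $C\sigma^{-C}(1+\|U\|_{C^1})$.

On the set $\{|s-s_0|<c\sigma^2,\ \theta_m<\sigma\}$ we have $\beta\equiv\vartheta_0$. There $V_\zeta$ solves a strongly elliptic equation with $C^2$ coefficients and vanishes on $\theta_m=0$. By Schauder estimates, its normal derivative at $(s_0,\omega)$, $\omega\in S$, is holomorphic in $\zeta$ and obeys a bound of the same form. For small real $\zeta$ this derivative equals $\lambda g(\lambda\omega)$ at $\lambda=Re^{s_0+\zeta\vartheta_0}$. Letting $s_0$ and $\vartheta_0$ vary, we have continued $\lambda g(\lambda\omega)$ to a neighborhood of $\{\lambda\in E_{t+\sigma}\setminus\{0\}:\Re\lambda\ge0\}$. Replacing $\omega$ by $-\omega$ gives the left half. By the Morrey--Nirenberg theorem on analyticity up to an analytic Dirichlet boundary \cite{MN}, $g$ is analytic at $0$. Hence the two continuations agree along the imaginary axis and extend across $0$. The maximum principle removes the factor $\lambda$.
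\end{proof}

\section{A gradient inequality}

In this section $R_j\to0$ are positive numbers and $N_j\ge1.1^j$ are integers. We pass to subsequences freely, keeping the original indices. Consider the convex domains
$$\mathcal D_j(c)=\Big\{(r,w)\in\C\times\C^p:\ |\Re w|<c,\ \ \Re r>-cR_j,\ \ \frac{|\Im r|}{R_j}+|\Im w|<c\Big(1-\frac{\Re r}{R_j}\Big)\Big\}.$$
We call a sequence $H=(H_j)$ {\em admissible} if the following holds for some $c,C>0$ and all large $j$.
\begin{enumerate}
\item[(i)] $H_j$ is holomorphic on $\mathcal D_j(c)$ and real at real points, and each of its derivatives, of order zero or more, is bounded uniformly in $j$.
\item[(ii)] For $l<N_j-C$, the coefficient $H^{(l)}(w)$ of $r^l$ in the Taylor expansion of $H_j$ at $r=0$ does not depend on $j$.
\end{enumerate}
The series $\sum r^lH^{(l)}$ may diverge. Nevertheless $H$ satisfies an inequality familiar for a single analytic function.

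\begin{proposition}\label{grad}
Let finitely many admissible sequences be given, together with real points $(r_j,w_j)$ such that $w_j\to0$ and $0<r_j\le(1-j^{-3})R_j$. Along a subsequence there are vectors $b_j\to0$ in $\R^p$ such that each of the given sequences $H$ satisfies
$$|(r\partial_r+b_j\cdot\nabla_w)H_j|\le C|H_j|+Ce^{-\sqrt{N_j}}\qquad\mbox{at }(r_j,w_j).$$
\end{proposition}

A {\em chart} consists of variables $z$, a monomial $z^\alpha\ne1$, real marked points $z_j\to0$ with $z_j^\alpha=r_j$, and an admissible map $w=\pi_j(r,z)$ with $\pi_j(0,0)=0$ and $\pi_j(r_j,z_j)=w_j$. We start with $z=(z_1,w)$ and $z^\alpha=z_1$. A variable $z_i$ is {\em free} if $\alpha_i=0$. To an admissible $H(r,z)$ we attach the formal series
$$\hat H(z)=\sum_l z^{l\alpha}H^{(l)}(z),$$
and $\cR$ denotes the ring of all such series. A series is {\em normal} if it is a monomial times a unit.

\begin{lemma}\label{closure}
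Admissibility is preserved by sums, products, derivatives, reciprocals of sequences with $H(0,0)\neq0$, and substitution of admissible maps $z=\pi(r,z')$ that vanish at the origin. Moreover:
\begin{enumerate}
\item[(a)] If $z=(z',z_p)$, $H(0,0)=0$ and $\partial_{z_p}H(0,0)\ne0$, then the solution $z_p=a_j(r,z')$ of $H_j=0$ is admissible.
\item[(b)] If $z_i$ divides $\hat H$, then $\hat H/z_i\in\cR$.
\item[(c)] If $\hat H=0$, then $H_j(r_j,z_j)=O(e^{-\sqrt{N_j}})$.
\end{enumerate}
\end{lemma}
\begin{proof}
An admissible map satisfies $|\Im\pi_j|\le C(|\Im r|+|\Im z'|)$, so substitutions are defined after decreasing $c$. The other operations in the first sentence are clear. In (a), first solve the equation at the real point $(\Re r,\Re z')$. Then use the contraction principle in the disc of radius $C(|\Im r|+|\Im z'|)$ about this solution. The disc lies in the domain of $H_j$ if $(r,z')\in\mathcal D_j(c')$ with $c'\ll c$. Implicit differentiation gives (i) and (ii).

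In (b), if $z_i$ is free we use $(H-H|_{z_i=0})/z_i$. Otherwise $z_i$ divides $H^{(0)}$, and we use $H^{(0)}/z_i+(z^\alpha/z_i)(H-H^{(0)})/r$. These are admissible by the integral formula for difference quotients.

For (c), choose $i$ with $\alpha_i>0$. Multiply $r_j$ by $s^{\alpha_i}$ and the $i$-th coordinate of $z_j$ by $s$, and let $\psi(s)$ be the value of $H_j$ at the resulting point. For small $c'>0$, the function $\psi$ is holomorphic and uniformly bounded in the triangle
$$\Re s>-c',\qquad|\Im s|<c'(1+c'j^{-3}-\Re s).$$
Since $\hat H=0$, the analytic function $\sum_{l<M}z^{l\alpha}H^{(l)}(z)$ is divisible by $z_i^M$ for every $M$. By (ii), $\psi$ vanishes to order at least $N_j-C$ at $s=0$. By Harnack's inequality, the Green function of the triangle with pole $0$ is at least $j^{-C}$ at $s=1$. The Schwarz lemma gives $|\psi(1)|\le C\exp(-(N_j-C)j^{-C})$.
\end{proof}

The next lemma follows the algorithms of \cite{BM,DS,RSW}. We give the proof because $r$ has to remain an exact monomial.

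\begin{lemma}\label{mono}
Given finitely many elements of $\cR$, there is a change of chart after which each of them is zero or normal.
\end{lemma}
\begin{proof}
We use induction on the number $p$ of variables; the case $p=1$ is trivial. If at some stage a coordinate of the marked points vanishes along a subsequence, that variable is free. We then set it equal to zero and conclude by induction. So, after changes of sign, we may always take the marked points to have positive coordinates. Factors of a normal series are normal, so it suffices to treat a single series $h\neq0$, the product of the given nonzero ones.

{\em Step 1: ordering monomials.} Let $z_a,z_b$ be two variables, and suppose that $z_a/z_b\to\varrho\in[0,\infty]$ at the marked points. If $\varrho=0$ we substitute $z_a=z_a'z_b'$, $z_b=z_b'$. If $\varrho=\infty$ we do the same with $a$ and $b$ interchanged. Otherwise we substitute
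\begin{equation}\label{third}
z_a=z_b'(\varrho+z_a')^{1-\eta},\qquad z_b=z_b'(\varrho+z_a')^{-\eta},\qquad\eta=\frac{\alpha_a}{\alpha_a+\alpha_b},
\end{equation}
with $\eta=0$ if both variables are free. Each of these blow-ups gives a chart and preserves normality. After (\ref{third}) the variable $z_a'$ is free.

Finitely many blow-ups make any finite set of monomials totally ordered by divisibility, up to units. To see this, let $z^\gamma$ be the quotient of two of them. If $\gamma$ has entries of both signs, blow up variables with a largest and a smallest entry. Either one of these two entries is replaced by their sum, which lies strictly between them, or (\ref{third}) reduces the number of variables in the quotient. So the process stops.

{\em Step 2: preparation.} Expand $h$ in monomials of the non-free variables, with coefficients that are series in the free ones. Among the monomials that occur, finitely many are minimal for divisibility, and we order these by Step 1. If (\ref{third}) is used, the number of non-free variables drops and we start again. Otherwise distinct monomials remain distinct. Hence we arrive at $h=z^\beta\tilde h$, where $z^\beta$ involves only non-free variables and $\tilde h$ remains nonzero when these are set to zero. If there is no free variable, $\tilde h$ is a unit and we are done. If there is one, a linear change of the free variables gives
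\begin{equation}\label{prep}
h=A(z')\,\tilde h(z',z_p),\qquad z_p\mbox{ free},\qquad\tilde h(0,z_p)\mbox{ of finite order }e,
\end{equation}
with $A,\tilde h\in\cR$.

{\em Step 3: induction on $e$ in (\ref{prep}).} If $e=0$, we make $A$ normal by the induction hypothesis in the variables $z'$. Let $e\ge1$. Translating $z_p$ by the solution of $\partial_{z_p}^{e-1}\tilde h=0$, which Lemma \ref{closure}(a) permits, we get
$$\tilde h=z_p^eU+\sum_{i\le e-2}b_i(z')z_p^i,\qquad U(0)\ne0,\quad b_i(0)=0,$$
with $U,b_i\in\cR$. By the induction hypothesis in $z'$, we may assume that $A$ and the nonzero $b_i$ are normal. If all $b_i$ vanish, we are done. Otherwise replace each variable of $z'$ by its $e!$-th power and apply Step 1 in $z'$. This produces a monomial $\mu(z')\neq1$ such that $\mu^{e-i}$ divides $b_i$ for all $i$, and at least one quotient is a unit.

Suppose that $z_p/\mu\to\infty$ at the marked points. After applying Step 1 to $z_p$ and $\mu$, the quotient $\mu/z_p$ is a power series vanishing at $0$. Then $\tilde h$ is $z_p^e$ times a unit, and $h$ is normal.

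Otherwise we may assume $z_p/\mu\to\varrho<\infty$, and we substitute $z_p=\mu\,(\varrho+z_p')$. Then $\tilde h=\mu^e\tilde h'$, and $\tilde h'(0,z_p')$ is a polynomial of degree $e$ in $\varrho+z_p'$. It has no term of degree $e-1$, and it has a nonzero term of lower degree. So it cannot have a root of multiplicity $e$, and we have reached (\ref{prep}) with a smaller $e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{grad}]
Apply Lemma \ref{mono} to the given sequences. In the final chart choose $i$ with $\alpha_i>0$, and put $\mathcal E=r\partial_r+\alpha_i^{-1}z_i\partial_{z_i}$. Then $\widehat{\mathcal EH}=\alpha_i^{-1}z_i\partial_{z_i}\hat H$ for every admissible $H(r,z)$, and $b_j=\mathcal E\pi_j(r_j,z_j)\to0$. The quantity to be estimated is $\mathcal E(H\circ\pi)$ at the marked point.

By Lemma \ref{closure}(b) we have $\widehat{H\circ\pi}=z^\beta\hat U$, where $U$ is admissible and either $U=0$ or $U(0,0)\ne0$. In both cases $|\mathcal E(z^\beta U)|\le C|z^\beta U|$ at the marked points. It remains to apply Lemma \ref{closure}(c) to $H\circ\pi-z^\beta U$ and to $\mathcal E(H\circ\pi-z^\beta U)$.
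\end{proof}

\section{Proof of our main results}\label{proof}

We first prove Theorem \ref{fb}. By elliptic regularity $u$ is $C^\infty$ up to $\Gamma$, and we extend it smoothly to a neighborhood of $0$. We take $e_m$ to be the inner normal at $0$. Let $X(y)=(y,0)+O(|y|^2)$ be the parametrization of $\Gamma$ by geodesic normal coordinates. By the Gauss lemma,
\begin{equation}\label{gauss}
\partial_aX\cdot(y\cdot\nabla)X=y_a,\qquad 1\le a\le m-1 .
\end{equation}
Given a parametrized hypersurface $\tilde X$ with unit normal $\tilde\nu$, $\tilde\nu(0)=e_m$, we shall use the Fermi coordinates $x=\tilde X(y)+y_m\tilde\nu(y)$. After multiplication by the Jacobian, $\Delta+q$ becomes $P=\dv(a\nabla)+b$, with $a^{im}=0$ for $i<m$. In our applications $a(0)=I$, so the Carleman estimates of Lemma \ref{carl} apply. They are stated in terms of the norms $\|h\|_{M,R}=\|(R/|Y|)^Mh\|_{L^2(B_R^+)}$.

\subsection{The case where $f|_\Gamma$ vanishes to infinite order}

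Write $\Gamma=\{x_m=h(x')\}$. The Taylor series of $h$ is a formal root of $f(x',\cdot)=0$. By Artin's theorem \cite{Ar}, a formal solution of an analytic equation can be approximated to any order by convergent solutions. Each convergent root vanishing at $0$ gives an irreducible factor of $f$, so there are only finitely many. Hence the Taylor series of $h$ converges, say to $h_0$.

Put $\varsigma=x_m-h_0(x')$, and write $f=\varsigma^df_1$ with $f_1\not\equiv0$ on $\{\varsigma=0\}$. Let $U_0$ be the Cauchy--Kowalevski solution of $\Delta U_0+qU_0=f$ with zero Cauchy data on $\{\varsigma=0\}$. Comparing lowest powers of $\varsigma$ gives $U_0=\varsigma^{d+2}U_1$ and $\partial_{x_m}U_0=\varsigma^{d+1}U_2$, with $U_2\not\equiv0$ on $\{\varsigma=0\}$. The function $\delta=\varsigma\circ X$ vanishes to infinite order at $0$, whereas $U_2\circ X$ has finite order.

We use the Fermi coordinates of $\Gamma$. The function $w=u-U_0$ solves $Pw=0$ for $y_m>0$. On $y_m=0$ we have
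\begin{equation}\label{cd}
w=-\delta^{d+2}U_1,\qquad\partial_{x_m}w=-\delta^{d+1}U_2 .
\end{equation}
The Cauchy data of $w$ thus vanish to infinite order at $0$, and therefore so does $w$. Fix $\epsilon>0$ with $(1-\epsilon)^5\frac{d+2}{d+1}\ge1+\epsilon$. Suppose that, for some large $M$ and small $R$,
\begin{equation}\label{it}
|w|\le(|Y|/R)^M\quad\mbox{in }B_R^+ .
\end{equation}
In this subsection $\lesssim$ hides a factor $(M/R)^C$. All local estimates are applied on balls of radius $|Y|/M$, on which the weight varies by a bounded factor. Each of them shrinks the region by a factor $e^{-C/M}$.

Lemma \ref{interp}(a) gives $|\nabla w|\lesssim(|y|/R)^{(1-\epsilon)M}$ on $y_m=0$. By (\ref{cd}) and Lemma \ref{interp}(b), $|\delta|^{d+1}\lesssim(|y|/R)^{(1-\epsilon)^2M}$. By (\ref{cd}) and Lemma \ref{interp}(a), the function $w_0(Y)=w(y,0)$ and its first two derivatives are $\lesssim(|Y|/R)^{M'}$, where $M'=(1-\epsilon)^3\frac{d+2}{d+1}M$. Let $\chi$ be a radial cut-off that drops from $1$ to $0$ in a shell of width $R/M$, at distance $CR/M$ from $|Y|=R$. Then $\|P(\chi(w-w_0))\|_{M',R}\lesssim1$. Lemma \ref{carl}(a) and local boundedness estimates now give $|w|\lesssim(|Y|/R)^{(1-\epsilon)^2M'}$. So (\ref{it}) holds with $(1+\epsilon)M$ in place of $M$, and with a radius $R'$ satisfying
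$$\log(1/R')\le\log(1/R)+CM^{-1}\log(M/R).$$

We can start this iteration because $w$ vanishes to infinite order. Since $M$ grows geometrically, the radii stay bounded away from zero. Thus $w=0$ near $0$. The zero set of $U_2\circ X$ is nowhere dense near $0$, so (\ref{cd}) gives $\delta=0$. Hence $\Gamma=\{\varsigma=0\}$ near $0$, and $\Gamma$ is analytic.

\subsection{Analytic approximations in the case of finite order}

From now on $f\circ X=f_0+O(|y|^{d+1})$, where $f_0\ne0$ is a homogeneous polynomial of degree $d$. Let $N_j=\lceil1.1^j\rceil$. For $j\ge j_0$ we define numbers $t_j\ge1$ and maps $X_j$ with
\begin{equation}\label{Xj}
X_j\in\cA_{t_j},\qquad\|X_j\|_{t_j}\le1,\qquad X_j=X+O(|y|^{N_j}),
\end{equation}
and we put $\tau_j=t_j/j^3$. First $j_0$ is taken large, and $X_{j_0}$ is the Taylor polynomial of $X$ of degree $N_{j_0}-1$. Then $t_{j_0}$ is taken large, depending on $j_0$. Given $t_j$, let $I_j$ be the set of those $t\ge t_j+10\tau_j$ for which some $X'\in\cA_t$ satisfies $\|X'\|_t\le1$ and $X'=X+O(|y|^{N_{j+1}})$. Taylor polynomials show that $I_j\neq\emptyset$. We choose $t_{j+1}\in I_j$ with
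\begin{equation}\label{opt}
t_{j+1}\le\inf I_j+\tau_j ,
\end{equation}
and a corresponding $X_{j+1}$. Our goal is to show that the increasing sequence $t_j$ is bounded.

When $j$ is fixed we write $N,t,\tau$ for $N_j,t_j,\tau_j$. The symbol $\lesssim$ now hides a factor $(Ne^t)^C$. Any gain $e^{-c\tau N}$ absorbs such a factor, because for given $c,C>0$ and large $j$
\begin{equation}\label{absorb}
(N_je^t)^C\exp(-c\,tN_j/j^3)\le2^{-j}\qquad\mbox{for all }t\ge1 .
\end{equation}
The difference $X_{j+1}-X_j$ vanishes to order $N_j$ and has norm at most $2$ in $\cA_{t_{j+1}}$. By Lemma \ref{alg}(a),(b) and (\ref{absorb}), any fixed derivative of it is at most $2^{-j}$ on $\Omega_{t_{j+1}+\tau_{j+1}}$ for large $j$. Summing, we get
\begin{equation}\label{bdd}
|(\partial^\alpha X_j)(\lambda\omega)|\le C_\alpha\quad\mbox{on }\Omega_{t_j+\tau_j},\qquad\mbox{for all $\alpha$ and all } j\ge j_0 .
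\end{equation}
Fix a large integer $K$, depending only on $d$. If $j_0$ and then $t_{j_0}$ are large enough, the constants $C_\alpha$ with $|\alpha|\le K$ do not depend on these two choices. Only these constants enter Proposition \ref{lin} below.

By (\ref{bdd}), $X_j$ and $\nabla X_j-\nabla X(0)$ are $O(e^{-t})$ on $\Omega_{t+\tau}$. Hence the unit normal $\nu_j$ of $X_j$ and the function $f_j=f\circ X_j$ satisfy bounds like (\ref{bdd}). By Taylor's formula, the function
\begin{equation}\label{Fj}
F_j(\lambda,\omega)=\lambda^{-d}f_j(\lambda\omega)=f_0(\omega)+O(|\lambda|)
\end{equation}
also has uniformly bounded derivatives of each order on $\Omega_{t+\tau}$.

Put $\rho_i=e^{-t-i\tau}$. In the Fermi coordinates of $X_j$, the hypersurface $\Gamma$ is a graph $y_m=\delta_j(y)$ over $|y|<\rho_1$. The function $\delta_j$ is bounded in $C^{K-1}$, it is $O(|y|^N)$, and $|\delta_j(y)|$ is comparable to $\dist(X_j(y),\Gamma)$. Since $X(y)=X_j(y^*)+\delta_j(y^*)\nu_j(y^*)$ with $y^*-y=O(|y|^N)$, we also have
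\begin{equation}\label{normal}
(X-X_j)\cdot\nu_j=\delta_j+O(|y|^{2N-1}).
\end{equation}

\begin{proposition}\label{lin}
For every $j\ge j_0$,
\begin{equation}\label{Hj}
|\delta_j(y)|\le(|y|/\rho_2)^{0.7N}\qquad\mbox{for }|y|\le\rho_2 .
\end{equation}
Moreover there is $g_j\in\cA_{t+5\tau}$ with $\|g_j\|_{t+5\tau}\lesssim1$ and $g_j=f_j\delta_j+O(|y|^{1.3N})$.
\end{proposition}
\begin{proof}
For $j=j_0$, (\ref{Hj}) holds if $t_{j_0}$ is large. We assume it for $j$, construct $g_j$, and deduce it for $j+1$. Write $\delta=\delta_j$. Local estimates are applied on balls of radius $|Y|/N$.

By Lemma \ref{interp}(a), $\delta$ and its first two derivatives are $\lesssim(|y|/\rho_2)^{0.68N}$ for $|y|\le\rho_3$. In the Fermi coordinates of $X_j$, equation (\ref{fbp}) reads $Pu=\mathsf f$ for $y_m\ge\delta(y)$, where $\mathsf f$ is $f$ times the Jacobian. The boundary conditions give $u=(y_m-\delta)^2\tilde u$, with $\tilde u$ bounded in $C^2$. Evaluating the equation on $\Gamma$ gives $2\tilde u(y,0)=f_j+O(|\delta|+|\nabla\delta|^2)$. Therefore
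\begin{equation}\label{neu}
|\partial_mu(y,0)+f_j\delta|\lesssim(|y|/\rho_2)^{1.36N}.
\end{equation}
Let $u_0(Y)=u(y,0)=\delta^2\tilde u(y,0)$. The function $Pu-\mathsf f$ is bounded in $C^2$ and vanishes for $y_m\ge\delta$, so it is $O(\delta^2)$ for $y_m\ge0$. Hence $h=P(u-u_0)-\mathsf f$ satisfies $|h|\lesssim(|Y|/\rho_3)^{1.36N}$ in $B_{\rho_3}^+$. Lemma \ref{carl}(b) provides a solution of $Pz=h$ that vanishes on $y_m=0$ and has $\|z\|_{1.34N,\rho_3}\lesssim1$. By local elliptic estimates,
\begin{equation}\label{zest}
|z|+|\nabla z|\lesssim(|Y|/\rho_3)^{1.3N}\quad\mbox{in }B_{\rho_4}^+ .
\end{equation}
Then $U=u-u_0-z$ solves $PU=\mathsf f$ and vanishes on $y_m=0$, and $\|U\|_{C^1}\lesssim1$.

We apply Proposition \ref{cont} with $R=\rho_4$ and $\sigma=1/N$. The hypotheses on the complex extensions follow from (\ref{bdd}). To check (\ref{orth}), note that $X_j$ satisfies (\ref{gauss}) up to an error that is $O(|y|^N)$ and bounded in $\cA_{t+\tau}$. By Lemma \ref{alg}(a) and (\ref{absorb}), the left side of (\ref{orth}) is therefore at most $R\sigma$ when $\theta_m=0$. It is also a Lipschitz function of $\theta$ with constant $CR$, so (\ref{orth}) holds. Thus $g_j=-\partial_mU(\cdot,0)$ satisfies $\|g_j\|_{t+5\tau}\lesssim1$. By (\ref{neu}) and (\ref{zest}),
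$$|g_j-f_j\delta|\lesssim(|y|/\rho_3)^{1.3N}\qquad\mbox{for }|y|\le\rho_4 .$$

In particular $g_j=O(|y|^N)$, so Lemma \ref{alg}(a) gives $|f_j\delta|\lesssim(|y|/\rho_5)^{0.99N}$ for $|y|<\rho_5$. If $e\in S$ and $f_0(e)\ne0$, then $|\partial_e^df_j|\ge c$ on this ball. Lemma \ref{interp}(b) yields $|\delta|\lesssim(|y|/\rho_5)^{0.9N}$ for $|y|\le\rho_6$. Using Lemma \ref{alg}(a) again, we find for $|y|<e^{-t_{j+1}-\tau_{j+1}}$ that
$$|\delta_{j+1}|\le C\big(|\delta_j|+|X_{j+1}-X_j|\big)\lesssim(|y|e^{t_{j+1}})^{0.9N}.$$
Since $0.9N\ge0.7N_{j+1}$, (\ref{absorb}) gives (\ref{Hj}) for $j+1$.
\end{proof}

From now on $j_0$ and $t_{j_0}$ are fixed and $j$ is large. The next lemma says that it is enough to control the Taylor series of $\delta_j$.

\begin{lemma}\label{rec}
Let $t+6\tau\le t^*\le2t$. Suppose that the coefficients of the expansion (\ref{exp}) of $\delta_j$ in powers of $\phi_{t^*}$ satisfy $|c_l|\lesssim1$ on $S$ for $l<N_{j+1}$. Then $t_{j+1}\le t^*+5\tau$.
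\end{lemma}
\begin{proof}
Lemma \ref{alg}(c) gives $p=\delta_j+O(|y|^{N_{j+1}})$ with $\|p\|_{t^*}\lesssim1$. Write $\tilde X=X_j$. We use polar coordinates $y=r\omega$ and finitely many charts $(\omega^a)$ on $S$, and we denote derivatives by subscripts. Decompose
$$X-\tilde X=\alpha\tilde X_r+\beta^a\tilde X_a+\gamma\nu_j,\qquad\alpha,\gamma=O(r^N),\quad\beta^a=O(r^{N-1}).$$
By (\ref{gauss}), $|X_r|^2=1$ and $X_r\cdot X_a=0$. The map $\tilde X$ satisfies these identities up to $O(r^{N-1})$ and $O(r^N)$ respectively. Expanding them and using (\ref{normal}), we get, modulo $O(r^{2N-2})$,
\begin{align*}
2\alpha_r&=1-|\tilde X_r|^2+2\delta_j\,\nu_j\cdot\tilde X_{rr},\\
(\tilde X_a\cdot\tilde X_b)\,\beta^b_r&=-\alpha_a-\tilde X_r\cdot\tilde X_a+2\delta_j\,\nu_j\cdot\tilde X_{ra}.
\end{align*}
The matrix $r^{-2}\tilde X_a\cdot\tilde X_b$ is uniformly invertible for complex $r\in E_{t+\tau}$. Replace $\delta_j$ and $\gamma$ by $p$, and integrate the two equations in turn from $r=0$, using Lemma \ref{alg}(b) for the derivatives of $p$. For each $\omega$ we obtain a holomorphic function of $r\in E_{t^*+\tau}$ that is $\lesssim1$ and agrees with $(X-\tilde X)(r\omega)$ up to $O(r^{N_{j+1}})$.

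By Lemma \ref{alg}(c) there is $Z=X-X_j+O(|y|^{N_{j+1}})$ with $\|Z\|_{t^*+\tau}\lesssim1$. Since $Z=O(|y|^N)$, Lemma \ref{alg}(a) and (\ref{absorb}) give $\|Z\|_{t^*+4\tau}\le1/2$. Also $\|X_j\|_{t^*+4\tau}\le1/2$. Thus $t^*+4\tau\in I_j$, and we conclude by (\ref{opt}).
\end{proof}

\subsection{The sequence $t_j$ is bounded}

Suppose, for a contradiction, that $t_j\to\infty$, and put $s_j=t_{j+1}-t_j$. We divide $g_j$ by $f_j$ by averaging over small complex circles, as in the proof of Hartogs' theorem. For $\omega_0\in S$ and $e\in\C^{m-1}$ let
\begin{equation}\label{avg}
p_e(\lambda)=\frac1{2\pi}\int_0^{2\pi}\frac{g_j}{f_j}\big(\lambda(\omega_0+e^{i\varphi}e)\big)\,d\varphi .
\end{equation}
We call $\{\omega_0+e^{i\varphi}e\}$ the circle of $e$. By Lemma \ref{alg}(b), $|g_j(\lambda\omega)|\lesssim1$ on $\Omega_{t+6\tau}$.

\medskip\noindent{\em Step 1: a rough bound.} Let $0<\eta<1$. By compactness of $S$, for each $\omega_0$ there is $e$ with $|e|<c_0\eta$ such that $|f_0|\ge c(\eta)>0$ on its circle. For large $j$, (\ref{Fj}) shows that $p_e$ is holomorphic and $\lesssim1$ on $E_{t+6\tau+\eta}$. By Proposition \ref{lin} and the mean value property, it agrees with the series $\delta_j(\lambda\omega_0)$ up to $O(\lambda^{N_{j+1}})$. Lemma \ref{rec} gives $s_j\le11\tau_j+\eta$. Hence $t_j=O(j)$ and $\tau_j=O(j^{-2})$. As $\eta$ is arbitrary, $s_j\to0$.

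We now put
$$\sigma=s_j+s_{j+1},\qquad t'=t+6\tau+\sigma/8,\qquad t^*=t'+\sigma/8 .$$
Note that $j^{-3}\le\sigma\to0$, so negative powers of $\sigma$ are $\lesssim1$. With $\Lambda$ from Lemma \ref{green}, and a large constant $L>\Lambda$ to be fixed in Step 3, define the boxes
$$Q(\vartheta_0)=\{\lambda:\ t'\le T(\lambda)\le t'+2\Lambda\sigma,\ \ |\arg\lambda-\vartheta_0|\le L\sigma\}.$$

\medskip\noindent{\em Step 2: choice of circles.} We claim that for large $j$, and for all $\omega_0\in S$ and $\vartheta_0$, there is $e$ with $|e|<c_0\sigma/8$ such that
\begin{equation}\label{low}
|F_j(\lambda,\omega)|\ge\sigma^{d+1}\qquad\mbox{for $\lambda\in Q(\vartheta_0)$ and $\omega$ on the circle of $e$}.
\end{equation}
If not, there is a subsequence of counterexamples, with centers $\omega_j$ and boxes $Q_j$. Pick $\lambda_j\in Q_j$. The two halves of $\partial E_0$ are parametrized by $\pm\xi(\varsigma)$, $\varsigma\in\R$, where $\xi=e^{-\kappa\vartheta^2+i\vartheta}$ and $\vartheta=\frac\pi2\sin\varsigma$. So we may assume that $\lambda_j=\pm r_j\xi(\varsigma_j)$ with a fixed sign, and that $(\varsigma_j,\omega_j)$ converges. Let $w$ be real analytic coordinates on $\R\times S$ centered at the limit, and let $R_j=e^{-t_j-\tau_j}$. Then $r_j\le(1-j^{-3})R_j$.

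For small $c$, the map $(r,w)\mapsto(\pm r\xi(\varsigma),\omega)$ sends $\mathcal D_j(c)$ into $\Omega_{t_j+\tau_j}$. Indeed, on $\mathcal D_j(c)$ we have $T(\pm r\xi)-t_j-\tau_j\ge\frac14(1-\Re r/R_j)$ and $\dist(\omega,S)\le Cc(1-\Re r/R_j)$. Let $h_j$ be any derivative $(\lambda\partial_\lambda)^a\partial_\omega^\alpha F_j$ with $a+|\alpha|\le d$. By (\ref{Xj}) and the bounds on $F_j$, the real and imaginary parts of $h_j$ at real points $(r,w)$ define admissible sequences. Proposition \ref{grad} gives, along a subsequence,
\begin{equation}\label{rad}
|\lambda\partial_\lambda h_j|\le o(1)|\nabla_\omega h_j|+C|h_j|+Ce^{-\sqrt{N_j}}\qquad\mbox{at }(\lambda_j,\omega_j).
\end{equation}

Let $\Pi_j(\zeta,\eta)$ be the Taylor polynomial of degree $d$ at $0$ of $F_j(\lambda_je^{\sigma\zeta},\omega_j+\sigma\eta)$, and let $M_j$ be the largest modulus of its coefficients. The derivatives of order $d$ of $f_0$ are constants, not all zero, so $M_j\ge c\sigma^d$. For $\lambda_je^{\sigma\zeta}\in Q_j$ and $|\eta|<c_0/8$, the Taylor remainder is $O(\sigma^{d+1})=o(M_j)$. Along a subsequence, $\Pi_j/M_j$ converges to a polynomial $\Pi\ne0$. Multiplying (\ref{rad}) by $\sigma^{a+|\alpha|+1}/M_j$, for $a+|\alpha|<d$, we find that $\partial_\zeta\Pi=0$. So $\Pi$ depends on $\eta$ only, and it has no zeros on some circle $\{e^{i\varphi}\eta_0\}$ with $|\eta_0|<c_0/8$. Then $e=\sigma\eta_0$ satisfies (\ref{low}) for large $j$. This contradiction proves the claim.

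\medskip\noindent{\em Step 3: comparison of the local quotients.} Fix $\omega_0\in S$. For each $\vartheta_0$ let $p_{\vartheta_0}$ be the average (\ref{avg}) over the circle given by Step 2. It is holomorphic and $\lesssim1$ on $Q(\vartheta_0)$. We compare it with
$$p^*=(X_{j+2}-X_j)\cdot\nu_j\in\cA_{t_{j+2}},$$
which equals $\delta_j+O(|y|^{N_{j+2}})$ by (\ref{normal}). Let $\dist(\omega,S)<c_0\sigma/8$. The function $\lambda^{-d}(g_j-f_jp^*)(\lambda\omega)$ is holomorphic and $\lesssim1$ on $E_{t'+\sigma}$. It vanishes to order $N_{j+2}$ at $0$, because $N_{j+2}+d\le1.3N$. By the Schwarz lemma it is $\lesssim\exp(-N_{j+2}G_{t'+\sigma})$. Divide by $F_j$, average over the circle, and use Lemma \ref{green}. With $G=G_{t'}$ this gives
\begin{equation}\label{deep}
|p_{\vartheta_0}(\lambda)-p^*(\lambda\omega_0)|\lesssim e^{-0.99N_{j+2}G(\lambda)}\qquad\mbox{on }Q(\vartheta_0)\cap\{T\ge t'+\Lambda\sigma\}.
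\end{equation}

Now let $|\vartheta_1-\vartheta_0|\le2\sigma$, and consider the long strip
$$Q'=\{t'\le T\le t'+\Lambda\sigma,\ \ |\arg\lambda-\vartheta_0|\le(L-2)\sigma\}.$$
For a suitable $C$, the subharmonic function $\log|p_{\vartheta_0}-p_{\vartheta_1}|+0.99N_{j+2}G-C\log(Ne^t)$ is nonpositive on the two long sides of $Q'$. On one side this is (\ref{deep}), and on the other $G=0$. On the two ends the function is at most $N_{j+2}\sup_{Q'}G$.

Let $\lambda\in Q'$ satisfy $T(\lambda)\ge t^*$ and $|\arg\lambda-\vartheta_0|\le\sigma$. The harmonic measure of the ends, seen from $\lambda$, is at most $Ce^{-cL}$. Moreover $\sup_{Q'}G\le CL^CG(\lambda)$. Indeed, by Lemma \ref{green}, $G$ increases along rays towards $0$, so it suffices to bound it at the level $T=t'+L\sigma$. We do this by integrating the bound for $\nabla\log G$ from $\lambda$ to that level and then along it. We fix $L$ so large that $Ce^{-cL}\cdot CL^C\le0.01$. Since $0.98N_{j+2}\ge N_{j+1}$, at such points $\lambda$ we have
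\begin{equation}\label{side}
|p_{\vartheta_0}-p_{\vartheta_1}|\lesssim e^{-N_{j+1}G}.
\end{equation}

\medskip\noindent{\em Step 4: patching.} Take a partition of unity $\chi_i(\arg\lambda)$ with bounded overlap, where $\chi_i$ is supported within $\sigma$ of an angle $\vartheta_i$ and $|\chi_i'|\le C/\sigma$. Let $\chi(T)$ decrease linearly from $1$ at $T=t'+\Lambda\sigma$ to $0$ at $T=t'+2\Lambda\sigma$, and be constant elsewhere. On $\overline{E_{t^*}}$ define the Lipschitz function
$$\tilde p=\chi\sum_i\chi_i\,p_{\vartheta_i}+(1-\chi)\,p^*(\lambda\omega_0).$$
Then $|\tilde p|\lesssim1$, and $\tilde p=p^*(\lambda\omega_0)$ near $0$. Write $\phi=\phi_{t^*}$. By (\ref{deep}), (\ref{side}) and the inequality $G_{t^*}\le G$, we have $|\partial_{\bar\lambda}\tilde p|\lesssim|\phi|^{N_{j+1}}$. For $l<N_{j+1}$, the Cauchy--Pompeiu formula expresses the coefficient of $\phi^l$ in $\delta_j(\lambda\omega_0)$ as
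$$c_l(\omega_0)=\frac1{2\pi i}\int_{\partial E_{t^*}}\frac{\tilde p\,d\phi}{\phi^{l+1}}-\frac1\pi\int_{E_{t^*}}\frac{\partial_{\bar\lambda}\tilde p\;\phi'}{\phi^{l+1}}\,dA .$$
Since $\int|\phi'|^2dA=\pi$, we get $|c_l(\omega_0)|\lesssim1$, uniformly in $\omega_0$. Lemma \ref{rec} now gives $s_j\le11\tau_j+\frac14(s_j+s_{j+1})$, that is,
$$3s_j\le44\tau_j+s_{j+1}\qquad\mbox{for all large }j .$$
We sum over $j$. Since $s_j$ is bounded and $\sum\tau_j<\infty$, we obtain $\sum s_j<\infty$. This contradicts $t_j\to\infty$.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{fb}]
Only the case of finite order remains. Since $t_j$ is bounded, (\ref{Xj}) and Cauchy's estimates show that the homogeneous terms of degree $l$ of all the $X_j$, and hence of $X$, are bounded by $C^l$ on $S$. By Kellogg's inequality, as in Lemma \ref{alg}, a bound of the same form holds on the complex unit ball. So the Taylor series of $X$ converges to an analytic immersion $X_\infty$, and $X_j\to X_\infty$ near $0$. By (\ref{Hj}), $\dist(X_j(y),\Gamma)\to0$ on a fixed neighborhood of $0$. Therefore $X_\infty$ parametrizes $\Gamma$ near $0$.
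\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that (\ref{nsp}) has a solution $u$. The wave $v$ is analytic and $D$ is connected, so $v$ does not vanish identically near $x_0$. After multiplying $u$ and $v$ by $i$ if necessary, the same is true of $\Re v$. Then $f=k^2(1-n)\Re v$ is a product of nonzero analytic germs, so $f\not\equiv0$. Theorem \ref{fb}, applied to $\Re u$ with $q=k^2n$, shows that $\partial D$ is analytic near $x_0$. This is a contradiction.
\end{proof}

The proof uses only that $v$ is analytic near $x_0$. It therefore also applies to transmission eigenfunctions, that is, to solutions of (\ref{nsp}) in which $v\in L^2(D)\setminus\{0\}$ satisfies the Helmholtz equation in $D$ alone.

\begin{corollary}
Let $D$, $n$ and $x_0$ be as in Theorem \ref{main}, and let $(u,v)$ be a transmission eigenfunction at a wave number $k>0$. Then $v$ has no real analytic extension to a neighborhood of $x_0$.
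\end{corollary}

\section{Applications to arbitrary incident waves}

Applying Theorem \ref{main} at every boundary point gives a global statement.

\begin{corollary}\label{glob}
Let $\partial D$ be of class $C^\infty$. Suppose that near each point of $\partial D$ the index $n$ is real analytic and not identically $1$. If a single incident wave $v\not\equiv0$, at a single wave number, is not scattered, then $\partial D$ is real analytic.
\end{corollary}

\noindent
In \cite{CV} this conclusion is obtained for plane waves and point sources, when $n\ne1$ on $\partial D$. For planar Herglotz waves, that paper assumes infinitely many non-scattering wave numbers and obtains analyticity on a dense open subset of $\partial D$. Those results require only a Lipschitz boundary, whereas Corollary \ref{glob} requires nothing of the wave.

A compact analytic hypersurface cannot contain an open piece of a hyperplane. So, for $n$ as above, any $C^\infty$ body with a flat patch on its boundary scatters all incident waves at all wave numbers. This includes the rounded cube of the introduction.

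\section{Remarks on non-radiating sources}

The outgoing solution of $\Delta u+k^2u=f\chi_D$ has zero far field exactly when it vanishes outside $D$. Applying Theorem \ref{fb} with $q=k^2$ to its real or imaginary part, we can drop the condition $f(x_0)\ne0$ from \cite[Theorem 7.1]{CV} at smooth boundary points.

\begin{theorem}
Let $f\in L^\infty(D)$ be real analytic and not identically zero near $x_0\in\partial D$. If $\partial D$ is $C^\infty$ near $x_0$ but not real analytic in any neighborhood of $x_0$, then the source $f\chi_D$ radiates at every wave number $k>0$.
\end{theorem}

\appendix
\section{Appendix}

\subsection{Interpolation and division}

\begin{lemma}\label{interp}
Let $B$ be a ball of radius $\varrho\le1$ centered at $y$. Let $\|h\|_{C^K(B)}\le C_0$ and $\eta>0$.
\begin{enumerate}
\item[(a)] If $|h|\le\eta$ on $B$, then $|\partial^\alpha h(y)|\le C\varrho^{-|\alpha|}\eta^{1-|\alpha|/K}$ for $|\alpha|<K$. The same holds for a half ball.
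\item[(b)] Let $f$ be real, with $|\partial_e^df|\ge c>0$ on $B$ for a unit vector $e$ and some $d<K$. If $|fh|\le\eta$ on $B$, then $|h(y)|\le C\varrho^{-d}\eta^{1-d/K}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $\eta\le1$. Put $\varrho'=\varrho\eta^{1/K}$. In (a), the Taylor polynomial of $h$ of degree $K-1$ is bounded by $C\eta$ on the concentric ball or half ball of radius $\varrho'$, which bounds its coefficients. In (b), take $K$ equally spaced intervals of length $\varrho'/2K$ in the segment $y+[0,\varrho']e$. By the mean value theorem for divided differences, each contains a point where $|f|\ge c'\varrho'^{\,d}$. Lagrange interpolation at these points gives $|h(y)|\le C(\eta\varrho'^{\,-d}+\varrho'^{\,K})$.
\end{proof}

\subsection{Carleman estimates}

\begin{lemma}\label{carl}
Let $P=\dv(a\nabla)+b$ have smooth real coefficients on $\overline{B_R^+}$. Assume that $a$ is symmetric, $a(0)=I$, $a^{im}=0$ for $i<m$, and $\|a\|_{C^4}+\|b\|_\infty\le C_0$. Let $0<\epsilon<1/2$. If $R$ is small and $M$ is large, depending only on $C_0$, $m$ and $\epsilon$, then the following holds.
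\begin{enumerate}
\item[(a)] If $v$ is smooth and vanishes on $y_m=0$, near $|Y|=R$, and to infinite order at $0$, then $\|v\|_{(1-\epsilon)M,R}\le C\|Pv\|_{M,R}$.
\item[(b)] If $\|h\|_{M,R}<\infty$, there is a solution of $Pz=h$ in $B_R^+$, with $z=0$ on $\{y_m=0\}\setminus\{0\}$, such that $\|z\|_{(1-\epsilon)M,R}\le C\|h\|_{M,R}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi_\pm=\pm\log|Y|+|Y|^{1/2}$. We show that for real $v$ as in (a) and large $\mu$,
\begin{equation}\label{ce}
\|e^{\mu\psi_\pm}v\|_{L^2(B_R^+)}\le C\|e^{\mu\psi_\pm}Pv\|_{L^2(B_R^+)} .
\end{equation}
In the coordinates $Y=e^s\theta$, with $\rD=(\partial_s,\nabla_\theta)$,
$$|Y|^{\frac{m+2}2}P\,|Y|^{-\frac{m-2}2}=\mathcal L+O(e^s),\qquad\mathcal L=\dv(A\rD)-\tfrac14(m-2)^2 .$$
Here the error is a potential, and $A-I$ is $O(e^s)$ together with its first three derivatives. Let $\psi=\pm s+e^{s/2}$. The vector field $W=A\rD\psi=\psi'\partial_s+O(e^s)$ is tangent to $\theta_m=0$, because $a^{im}=0$. We have $e^{\mu\psi}\mathcal Le^{-\mu\psi}=\mathcal S+\mathcal T$, where
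$$\mathcal S=\mathcal L+\mu^2W\cdot\rD\psi,\qquad\mathcal T=-\mu(2W\cdot\rD+\dv W).$$
Put $V=e^{\mu\psi}|Y|^{(m-2)/2}v$. Integration by parts on the cylinder produces no boundary terms, and gives
$$2\langle\mathcal SV,\mathcal TV\rangle\ge\int4\mu\psi''V_s^2+4\mu^3\psi'^2\psi''V^2-C\int\mu e^s|\rD V|^2+(\mu^3e^s+\mu e^{s/2})V^2 .$$
Pairing $\mathcal SV$ with $e^sV$ shows that $C\mu\int e^s|\rD V|^2\le\|\mathcal SV\|^2+C'\mu^3\int e^sV^2$. Since $\psi''=e^{s/2}/4$, for small $R$ and large $\mu$ we obtain
$$\|(\mathcal S+\mathcal T)V\|^2\ge c\mu^3\int e^{s/2}V^2 .$$
The right side absorbs the potential $O(e^s)$. In the original variables this reads $\||Y|^{-3/4}e^{\mu\psi}v\|\le C\||Y|e^{\mu\psi}Pv\|$, which implies (\ref{ce}).

For small $R$ we have $0\le R^{1/2}-|Y|^{1/2}\le\epsilon\log(R/|Y|)$ in $B_R^+$. Part (a) therefore follows from (\ref{ce}) with $\psi_-$ and $\mu=M$. For (b), use $\psi_+$ and $\mu=(1-\epsilon)M$. By the Hahn--Banach theorem there is $z$ with $\|e^{-\mu\psi_+}z\|\le C\|e^{-\mu\psi_+}h\|$ and $\int zPv=\int hv$ for all $v$ as in (a). By elliptic regularity, $z$ solves the Dirichlet problem away from $0$, and the stated bound follows from the same comparison of weights.
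\end{proof}

\end{document}
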